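\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
{\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{ex}[definition]{Example}}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{introdef}{Definition}
\renewcommand{\theintrodef}{\Alph{introdef}}
\newtheorem{introthm}[introdef]{Theorem}
\newtheorem*{conj}{Conjecture}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Nlc}{\mathrm{Nlc}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\db}{\bar\partial}

\begin{document}

\begin{center}
{\Large\bf Bondal's conjecture for holonomic\\ and log canonical Poisson manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
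\end{center}

\begin{abstract}\noindent
Bondal conjectured that the locus where a Poisson structure on a Fano manifold has rank at most $2k$ has dimension at least $2k+1$. Beauville conjectured the same bound on every projective manifold, provided the locus is not empty. We prove both conjectures, in every dimension and for every $k$, when the symplectic leaves with unimodular isotropy are algebraic. The other leaves may be transcendental. This covers all holonomic Poisson manifolds. We also prove both conjectures for log symplectic manifolds with log canonical degeneracy divisor.

The proof descends from an algebraic leaf to the locus where its volume form fails to be log canonical. We show that this locus is large and that its general leaves again have unimodular isotropy. At the end of the descent, residues of the symplectic form give an invariant closed current.
\end{abstract}

\setcounter{tocdepth}{2}
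\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Androulidakis and Zambon \cite{AZ} proposed to sort Poisson structures by the singularities of their symplectic foliation, and they determined the first class, that of almost regular structures. It contains every structure which is symplectic on a dense open set, however complicated its smaller leaves are. For holomorphic Poisson structures on projective manifolds, these smaller leaves are expected to obey a strong global law. In this paper we prove that law for a wide class of Poisson structures.

\paragraph{\underline{The conjectures of Bondal and Beauville}}

Let $(X,\pi)$ be a complex projective Poisson manifold. Write $\rk\,\pi$ for the maximal rank of $\pi$, and put
\[
D_{2k}=\{x\in X:\ \rk\,\pi_x\le 2k\}.
\]

\begin{conj}
\begin{enumerate}
\item[i)] \emph{(Bondal \cite{Bo})} If $X$ is Fano and $0\le 2k<\dim X$, then $\dim D_{2k}\ge 2k+1$.
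\item[ii)] \emph{(Beauville \cite[Conj.~5]{Be})} If $0\le 2k<\rk\,\pi$ and $D_{2k}\neq\emptyset$, then $\dim D_{2k}\ge 2k+1$.
\end{enumerate}
\end{conj}

There is no local reason for this: the linear Poisson structure on $\mathfrak{sl}_2^*$ has an isolated zero. Bondal's bound is known for $2k\ge\dim X-5$, by work of Polishchuk \cite{Po}, Gualtieri--Pym \cite{GP} and Druel--Pereira--Pym--Touzet \cite{DPPT2}. In particular it holds in dimension at most five. Aza \cite{Az} obtained the bound for at least half of the loci involved. We are concerned with all the loci at once, in arbitrary dimension.

\paragraph{\underline{Characteristic leaves}}

\begin{introdef}\label{def:A}
Let $S$ be a symplectic leaf of dimension $2m$, with symplectic form $\omega$. We call $S$
\begin{itemize}
\item \emph{characteristic} if the modular vector field is tangent to $S$, or equivalently if the isotropy Lie algebras along $S$ are unimodular;
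\item \emph{algebraic} if its Zariski closure has dimension $2m$;
\item \emph{log canonical} if it is algebraic and $\omega^m$ has at most simple poles on a normal crossing compactification of $S$.
\end{itemize}
\end{introdef}

The first term is taken from \cite{MPS}. Our main result is the following.

\begin{introthm}\label{thm:B}
Let $(X,\pi)$ be a projective Poisson manifold and $0\le 2k<\rk\,\pi$. Assume one of the following:
\begin{enumerate}
\item[i)] every characteristic leaf of dimension $>2k$ is algebraic;
\item[ii)] some leaf of dimension $>2k$ is log canonical.
\end{enumerate}
Then either $\dim D_{2k}\ge 2k+1$, or for some $r>k$ there is a holomorphic $2r$-form $\alpha$ on $X$ with $\alpha(\pi^r)=1$. In the second case $D_{2k}$ is empty.
\end{introthm}

So Beauville's conjecture holds for every $k$ in these two classes:
\begin{itemize}
\item \emph{Holonomic} Poisson manifolds in the sense of Pym--Schedler \cite{PS}. They have finitely many characteristic leaves, so they satisfy i).
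\item \emph{Log canonical} Poisson manifolds. By this we mean that $\dim X=2m$, $\pi^m\neq0$, and the pair $(X,\Delta)$ is log canonical, where $\Delta$ is the divisor of $\pi^m$. Their open leaf satisfies ii).
\end{itemize}
On Fano manifolds we obtain somewhat more.

\begin{introthm}\label{thm:C}
Let $(X,\pi)$ be a Fano Poisson manifold and $0\le 2k<\dim X$. Then $\dim D_{2k}\ge 2k+1$ in each of the following cases:
\begin{enumerate}
\item[i)] every characteristic leaf of dimension $\ge 2k+4$ is algebraic, for instance if $\pi$ is holonomic;
\item[ii)] $\pi$ lies on an irreducible component of the space of Poisson structures on $X$ which contains a log canonical structure;
\item[iii)] $\pi$ is generically symplectic with reduced degeneracy divisor, and $2k=\dim X-6$.
\end{enumerate}
\end{introthm}

The hypothesis in i) is automatic when $2k\ge \dim X-4$, so the bounds of \cite{Po,GP} are special cases.

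\paragraph{\underline{Descending through the singularities}}

When all leaves are algebraic, the bound follows from a Hodge-theoretic argument that goes back to Esteves--Kleiman \cite{EK}. It was extended in \cite[\S 3]{DPPT1} and \cite{DPPT2} from invariant subvarieties to invariant closed positive currents, and we recall it in \S\ref{sub:forms}. However, the leaves inside a degeneracy locus are often transcendental, already for toric Poisson structures. The difficulty is to find a current at the required depth of the stratification.

We do this in two steps. In \S\ref{sub:lccurrent} we construct currents on the smallest strata in the closure of a log canonical leaf. In \S\ref{sec:leaves} and \S\ref{sec:faithful} we show how to reach such a leaf. The mechanism is the following theorem, which we prove in a form that can be iterated.

\begin{introthm}\label{thm:D}
Let $(X,\pi)$ be a generically symplectic projective Poisson manifold with degeneracy divisor $\Delta$. Every component of the locus where $(X,\Delta)$ is not log canonical has codimension at most three, and its general leaves are characteristic.
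\end{introthm}

The codimension bound is a logarithmic variant of Flenner's extension theorem \cite{Fl}. Our study of the strata through forms on a resolution is modelled on Kaledin's treatment of symplectic singularities \cite{Ka1}. The twisting of a valuation by a torus in \S\ref{sub:descent} is borrowed from K-stability \cite{Li}.

We do not prove the two conjectures in full. The remaining case is described in \S\ref{sub:concl}.

\paragraph{Conventions:} Varieties are complex, reduced and irreducible, and $\dim\emptyset=-1$. Throughout, $(X,\pi)$ is a connected projective Poisson manifold of dimension $n$. We write $\xi_f$ for the Hamiltonian vector field of $f$, and $\pi^r$ for $\wedge^r\pi$.

\section{Algebraic leaves and their resolutions}\label{sec:leaves}

In this section we attach to an algebraic leaf its non log canonical locus. We characterize this locus by valuations and bound its codimension.

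\subsection{Poisson subvarieties}

A closed subvariety of $X$ is \emph{Poisson} if its ideal is preserved by all Hamiltonian vector fields, that is, if it is a union of leaves. The Zariski closure of a leaf is Poisson. If $V$ is Poisson, so are the components of its singular locus and of $V\cap D_{2k}$ \cite{Po}.

\begin{lemma}\label{lem:min}
Let $V\not\subset D_{2k}$ be a Poisson subvariety. Let $W\subset V$ be a Poisson subvariety of least dimension with $W\not\subset D_{2k}$. Then $W\setminus D_{2k}$ is smooth, and $\pi$ has constant rank on it.
\end{lemma}
\begin{proof}
The singular locus of $W$ and the locus in $W$ where the rank drops are finite unions of smaller Poisson subvarieties. Hence they lie in $D_{2k}$.
\end{proof}

A local volume form defines a modular vector field $Z$ by $Z(f)=\mathrm{div}\,\xi_f$. It preserves $\pi$, and changing the volume form changes it by a Hamiltonian vector field. If $\xi_f(w)=0$, then $Z(f)(w)$ is the trace of the linear part of $\xi_f$ at $w$, and it depends only on $df_w$. So the leaf through $w$ is characteristic if and only if all these traces vanish.

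The points lying on characteristic leaves of dimension $2r$ form the locally closed algebraic set
\[
\{x\in D_{2r}\setminus D_{2r-2}:\ (\pi^r\wedge Z)_x=0\}.
\]
In particular, if there are only finitely many characteristic leaves, then they are algebraic.

\subsection{The non log canonical locus}\label{sub:nlc}

Let $P$ be the closure of an algebraic leaf $(P^\circ,\omega)$ of dimension $2m>0$. Then $P^\circ=P\setminus D_{2m-2}$. Let $W\subset P$ be any Poisson subvariety.

We apply functorial resolution to $P$, and then functorial principalization to the ideals of $P\setminus P^\circ$ and, if $W\ne P$, of $W$ \cite[Thms.~3.35, 3.36]{Ko}. This gives a composition of blow-ups $e\colon M\to P$ with the following properties.
\begin{enumerate}
\item[(R1)] $M$ is a projective manifold, $e$ is an isomorphism over $P^\circ$, and $E=M\setminus P^\circ=\bigcup E_i$ is a simple normal crossing divisor. Some divisor supported on $E$ is $e$-ample.
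\item[(R2)] If $W\neq P$, then $e^{-1}(W)$ is a union of components of $E$.
\item[(R3)] Hamiltonian vector fields lift to vector fields on $M$ tangent to every $E_i$.
\end{enumerate}
Property (R3) holds by functoriality, because Hamiltonian flows preserve the ideals used; see \cite[\S4]{GKK}.

Let $b_i\in\mathbb Z$ be the order of vanishing along $E_i$ of $\pi^m$, regarded as a rational section of $\det T_M(-\log E)$. Thus $\omega^m$ has a pole of order $b_i+1$ along $E_i$. Put
\[
\Nlc(P)=\bigcup_{b_i>0}e(E_i).
\]
The leaf is log canonical exactly when $\Nlc(P)=\emptyset$.

Call a real valuation $v$ of $\CC(P)$, trivial on $\CC$, \emph{excessive} if there is $\epsilon>0$ such that
\begin{equation}\label{eq:exc}
v\big(\pi^m(dg_1,\dots,dg_{2m})\big)\ \ge\ v(g_1)+\dots+v(g_{2m})+\epsilon
\end{equation}
for all non-zero $g_j\in\CC(P)$. The expression $\pi^m(d\log g_1,\dots,d\log g_{2m})$ is additive in each $\log g_j$. So it suffices to check \eqref{eq:exc} on a subring with fraction field $\CC(P)$.

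\begin{lemma}\label{lem:val}
If $b_i>0$, then $\mathrm{ord}_{E_i}$ is excessive. Conversely, the centre on $P$ of an excessive valuation lies in $\Nlc(P)$. In particular $\Nlc(P)$ does not depend on $e$.
\end{lemma}
\begin{proof}
Logarithmic vector fields do not decrease $\mathrm{ord}_{E_i}$, which gives the first claim.

Let $v$ be excessive, and choose a closed point of its centre on $M$. Choose local equations $y_1,\dots,y_c$ of the components $E_1,\dots,E_c$ through this point. Complete them by units $y_{c+1},\dots,y_{2m}$ so that the $d\log y_j$ form a frame of $\Omega^1_M(\log E)$. Then $\pi^m(d\log y_1,\dots,d\log y_{2m})$ is a unit times $\prod_{i\le c}y_i^{b_i}$. By \eqref{eq:exc} we get $\sum b_iv(y_i)>0$. Hence some $i$ has $b_i>0$ and $v(y_i)>0$, and the centre of $v$ lies in $E_i$.
\end{proof}

\subsection{The codimension bound}

We use two published results.
\begin{itemize}
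\item \emph{Extension} \cite[Thm.~1.5]{GKKP}. Let $(Y,\Delta)$ be a log canonical pair, with $Y$ normal and $\Delta$ effective. A differential form which has logarithmic poles along $\lfloor\Delta\rfloor$ outside a subset of codimension two is logarithmic on a log resolution.
\item \emph{Steenbrink vanishing} \cite[Thm.~2]{St}. In the situation of (R1), we have $R^je_*\big(\Omega^i_M(\log E)(-E)\big)=0$ for $i+j>\dim M$.
\end{itemize}

\begin{prop}\label{prop:codim}
\begin{enumerate}
\item[i)] Over $P\setminus\Nlc(P)$, the form $\omega$ is a section of $\Omega^2_M(\log E)$.
\item[ii)] Every component $\Sigma$ of $\Nlc(P)$ is a Poisson subvariety, and $\dim\Sigma\ge 2m-3$.
\end{enumerate}
\end{prop}
\begin{proof}
i) The Poisson structure lifts to the normalization $P^\nu$ \cite{Ka2}. So the divisor $\Delta$ of $\pi^m$ on $P^\nu$ is effective, and $K_{P^\nu}+\Delta\sim0$. Over $P\setminus \Nlc(P)$ all $b_i$ are $\le0$, which says that $(P^\nu,\Delta)$ is log canonical there. At the generic point of a component of $\Delta$ in this open set, $\pi$ is regular and $\pi^m$ has a simple zero. Hence $\omega$ has a simple pole there, and being closed it is logarithmic. Now apply the extension theorem.

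ii) We have $\Sigma=e(E_i)$ for some $i$ with $b_i>0$, so $\Sigma$ is Poisson by (R3). Let $\eta$ be its generic point and $c$ its codimension in $P$. Let $M_\eta$ be the base change of $M$ to $\mathrm{Spec}\,\cO_{P,\eta}$.

By i), $\omega$ is a section of $\mathcal E=\Omega^2_M(\log E)$ on $M_\eta\setminus e^{-1}(\eta)$. The obstruction to extending it lies in $H^1_{e^{-1}(\eta)}(M_\eta,\mathcal E)$. By Grothendieck duality for $e$ and local duality over the $c$-dimensional ring $\cO_{P,\eta}$, this module is the Matlis dual of
\[
R^{c-1}e_*(\mathcal E^\vee\otimes K_M)_\eta=R^{c-1}e_*\big(\Omega^{2m-2}_M(\log E)(-E)\big)_\eta .
\]
If $c\ge4$, this vanishes by Steenbrink's theorem. Then $\omega$, and with it $\omega^m$, is logarithmic along $E_i$. This contradicts $b_i>0$.
\end{proof}

\section{Faithful subvarieties}\label{sec:faithful}

We wish to show that the general leaves of $\Nlc(P)$ are characteristic. To iterate this, we need a property stronger than being characteristic. We introduce it here, and show that it passes to general algebraic leaves and to their non log canonical loci.

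\subsection{Definition and first properties}

Fix $w\in X$ and let $(R,\fm)$ be the completion of $\cO_{X,w}$. If $V\ni w$ is a subvariety with ideal $I_V$, then $I_VR$ is a radical ideal. We call its minimal primes the \emph{branches} of $V$ at $w$. Recall that all ideals of $R$ are closed in the $\fm$-adic topology.

Let $f\in R$ satisfy $\xi_f(w)=0$. Let $\delta$ be the semisimple part of $\xi_f$. This is the derivation that acts on every $R/\fm^j$ as the semisimple part of $\xi_f$, hence as a polynomial in $\xi_f$ without constant term. The following facts are standard.
\begin{enumerate}
\item[(J1)] In suitable formal coordinates, $\delta=\sum\lambda_ix_i\partial_{x_i}$ with $\lambda_i\in\CC$.
\item[(J2)] $\delta$ preserves $\pi$, and it preserves every submodule of $R^a$ which is preserved by $\xi_f$.
\item[(J3)] The branches of a Poisson subvariety are preserved by $\xi_f$, hence by $\delta$.
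\end{enumerate}
We say that $\delta$ \emph{vanishes on} a branch $\fp$ if $\delta(R)\subset\fp$. Equivalently, $x_i\in\fp$ whenever $\lambda_i\neq0$.

\begin{definition}
A Poisson subvariety $V\subset X$ is \emph{faithful} if the following holds for all $w\in V$ and all $f$ as above: if $\delta$ vanishes on some branch of $V$ at $w$, then $\delta=0$.
\end{definition}

Clearly $X$ is faithful.

\begin{lemma}\label{lem:char}
If $V$ is faithful, its leaves of maximal dimension are characteristic.
\end{lemma}
\begin{proof}
Let $2r$ be this dimension, and let $w\in V$ be a smooth point of rank $2r$. In a Weinstein chart at $w$ we have $X=S\times N$ and $V=S\times V_N$, where the Poisson structure of $N$ vanishes along $V_N$.

Every covector in $\ker\pi^\sharp_w$ is $df_w$ for a function $f$ on $N$. Then $\xi_f$ vanishes on $V$, and so does $\delta$. Hence $\delta=0$, and $Z(f)(w)=0$. Thus $\pi^r\wedge Z$ vanishes on a dense subset of $V$, and therefore on all of $V$.
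\end{proof}

\begin{lemma}\label{lem:leaf}
Let $V$ be faithful, and suppose that its leaves of maximal dimension are algebraic. Then the closure $P$ of a general leaf of $V$ is faithful.
\end{lemma}
\begin{proof}
The foliation of $V$ is given by the fibres of a rational map; see for instance \cite[Lemma 2.4]{LPT}. So for general $P$, the ring $\cO_{V,P}$ is regular, and its maximal ideal is generated by rational functions $g_1,\dots,g_q$ which are constant along the leaves.

Suppose that $\delta$ vanishes on a branch $\fq$ of $P$ at $w$, and let $\fp\subset\fq$ be a branch of $V$. The $g_i$ generate the maximal ideal of the local domain $A=(R/\fp)_\fq$, and they are killed by $\xi_f$. The module
\[
\{(a,b)\in R^2:\ a=g_ib \text{ in } A\}
\]
is preserved by $\xi_f$, hence by $\delta$. This gives $\delta(g_i)=0$.

Since $\delta$ also acts by zero on the residue field of $A$, it acts by zero on the associated graded ring of $A$. If $\lambda_i\ne0$ and $x_i\notin\fp$, the leading term of $x_i$ would be an eigenvector in that ring with eigenvalue $\lambda_i$. So $\delta$ vanishes on $\fp$. As $V$ is faithful, $\delta=0$.
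\end{proof}

\subsection{Descent to the non log canonical locus}\label{sub:descent}

\begin{prop}\label{prop:descent}
Let $P$ be the closure of an algebraic leaf of dimension $2m>0$, and assume that $P$ is faithful. Then every component $\Sigma$ of $\Nlc(P)$ is faithful.
\end{prop}

The idea is that a torus which preserves $\pi^m$ and fixes $\Sigma$ can be used to push an excessive valuation off $\Sigma$.

\begin{proof}
Suppose that $\delta$ vanishes on a branch $\fq$ of $\Sigma$ at $w$. It suffices to show that $\delta$ vanishes on some branch of $P$.

\medskip\noindent
{\bf Step 1:} \emph{There are a branch $\fp$ of $P$ and a valuation $v\colon R\to\mathbb Z_{\ge0}\cup\{\infty\}$ such that $\{v=\infty\}=\fp$, $\{v>0\}=\fq$, and}
\begin{equation}\label{eq:formal}
v\big(\pi^m(dg_1,\dots,dg_{2m})\big)\ge v(g_1)+\dots+v(g_{2m})+1\qquad\text{for all } g_j\in R.
\end{equation}

Choose $E_i$ with $e(E_i)=\Sigma$ and $b_i>0$. Let $\cO$ be the local ring of $M$ at the generic point of $E_i$, and $y$ a uniformizer. Put $A=\cO_{P,w}$ and $\hat A=R/I_PR$. The map $A\to\hat A$ is flat with geometrically reduced fibres, and $\fq$ is a generic point of its fibre over the generic point of $\Sigma$.

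Localize $\cO\otimes_A\hat A$ at a prime which is minimal over $(y)$ and lies over $\fq$. Such a prime exists because $\CC(E_i)\otimes_{\CC(\Sigma)}\mathrm{Frac}(R/\fq)\ne0$. The resulting ring $\cO'$ is flat over $\cO$, and $\cO'/(y)$ is a field. So $\cO'$ is a discrete valuation ring with uniformizer $y$.

Let $v$ be the pullback of its valuation to $R$. Then $\{v>0\}=\fq$. The field $\cO'[1/y]$ is a localization of $\hat A$, so $\{v=\infty\}$ is a branch $\fp$ of $P$.

Write $\pi^m=h\,\zeta_1\wedge\dots\wedge\zeta_{2m}$, where $h\in y^{b_i}\cO$ and the $\zeta_j$ are derivations of $\cO$ preserving $(y)$. Let $z_1,\dots,z_n$ be algebraic coordinates of $X$ at $w$. The formula
\[
\zeta_j(g)=\sum_a\zeta_j(z_a)\,\partial g/\partial z_a\qquad (g\in R)
\]
extends $\zeta_j$ to a derivation of $\cO'$. It still preserves $(y)$, so it does not decrease the valuation. This proves \eqref{eq:formal}.

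\medskip\noindent
{\bf Step 2:} \emph{Twisting $v$.} Assume for a contradiction that $\delta$ does not vanish on $\fp$. In the coordinates of (J1), some $x_i\notin\fp$ has $\lambda_i\ne0$. Choose a $\mathbb Q$-linear map $\ell\colon\CC\to\mathbb Q$ such that all $k_j=\ell(\lambda_j)$ are integers and $k_i<0$.

Give $x_j$ the weight $k_j$. Every $g\in R$ is a convergent sum $\sum_{k\in\mathbb Z}g_k$ of components of weight $k$. By (J2), $\pi$ has weight zero. By (J3), $g\in\fp$ if and only if all $g_k\in\fp$. Moreover $g_k\in\fq$ for $k\neq0$, because $\delta$ vanishes on $\fq$. Define
\[
u=\min\Big\{\frac{v(x_j)}{|k_j|}:\ k_j<0,\ x_j\notin\fp\Big\}\in\mathbb Q_{>0},
\qquad
v'(g)=\inf_{k\in\mathbb Z}\big(v(g_k)+uk\big).
\]

We claim that $v'$ is a non-negative valuation on $R$ with $\{v'=\infty\}=\fp$, and that it satisfies \eqref{eq:formal}. The ideals $\{v\ge a\}$ are closed, so $v$ can be estimated termwise on convergent sums.

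By the choice of $u$ we have $v(x_j)+uk_j\ge0$ for all $j$. Hence $v'\ge0$. The finite values of $v(g_k)+uk$ lie in a discrete set, and $v(g_k)+uk\ge uk\to\infty$ as $k\to+\infty$. So for $g\notin\fp$ the infimum is attained, and there is a largest index $a(g)$ at which it is attained.

The inequalities $v'(g+h)\ge\min(v'(g),v'(h))$ and $v'(gh)\ge v'(g)+v'(h)$ follow termwise. In the component of $gh$ of weight $a(g)+a(h)$, the term $g_{a(g)}h_{a(h)}$ has strictly smaller $v$ than all the others. Hence $v'(gh)=v'(g)+v'(h)$.

Finally, since $\pi$ has weight zero, the component of weight $k$ of $\pi^m(dg_1,\dots,dg_{2m})$ is a convergent sum of terms $\pi^m(dh_1,\dots,dh_{2m})$. Here each $h_j$ is a component of $g_j$, and the weights of the $h_j$ add up to $k$. Applying \eqref{eq:formal} to each term shows that $v'$ satisfies \eqref{eq:formal} too. This proves the claim.

\medskip\noindent
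{\bf Step 3:} \emph{The centre has moved.} Let $\fq'=\{v'>0\}$, a prime ideal. If $g\notin\fq$, then $g_0\notin\fq$, so $v'(g)=0$. Thus $\fq'\subset\fq$. The inclusion is strict, because a coordinate $x_j$ at which $u$ is attained lies in $\fq$ and has $v'(x_j)=0$.

Since $\fq$ is minimal over $I_\Sigma R$, the prime $\fq'\cap\cO_{X,w}$ is strictly contained in $I_\Sigma$. Now $v'$ restricts to an excessive valuation of $\CC(P)$, and we have shown that its centre strictly contains $\Sigma$. By Lemma \ref{lem:val} this centre lies in $\Nlc(P)$. This is impossible, as $\Sigma$ is a component of $\Nlc(P)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Take $P=X$, which is faithful. Then $\Nlc(X)$ is the locus where $(X,\Delta)$ is not log canonical. Apply Propositions \ref{prop:codim} and \ref{prop:descent}, and then Lemma \ref{lem:char}.
\end{proof}

\section{Invariant currents}\label{sec:currents}

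Throughout this section $B=D_{2k}$. We first recall why an invariant current on a stratum just outside $B$ forces $B$ to be large or empty. Then we construct such currents in the closure of a log canonical leaf.

\begin{definition}
Let $W\not\subset B$ be a Poisson subvariety such that $W\setminus B$ is smooth and $\pi$ has constant rank $p=2r$ on it. An \emph{invariant current} on $W\setminus B$ is a non-zero closed positive current $T$ of bidimension $(p,p)$ on $X\setminus B$, supported on $W\setminus B$, such that $T(\beta)=0$ whenever $\beta$ restricts to zero on every leaf in $W\setminus B$.
\end{definition}

\subsection{From currents to holomorphic forms}\label{sub:forms}

The next proposition is a version, for Poisson subvarieties, of arguments in \cite[\S3]{DPPT1}; compare also \cite[Thm.~5.6]{LPT}.

\begin{prop}\label{prop:forms}
Suppose that $\dim B\le 2k$ and that $W\setminus B$ carries an invariant current $T$. Then there is a holomorphic $2r$-form $\alpha$ on $X$ with $\alpha(\pi^r)=1$.
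\end{prop}
\begin{proof}
Note that $r>k$, so $\dim B\le p-2$. Embed $X$ in a projective space. Let $\kappa$ be the Fubini--Study form, normalized so that $dd^c\log|s|^2=-\kappa$ off the zeros of a linear form $s$. Write $\iota$ for contraction with $\pi^r$. It commutes with $\db$.

\medskip\noindent
{\bf Claim:} \emph{The class of $\iota\kappa^p$ in $H^p(X,\cO_X)$ is not zero.}

Pick $w_0\in\mathrm{supp}\,T$, and general linear forms $s_1,\dots,s_p$ vanishing at $w_0$. Then $s_1,\dots,s_{p-1}$ have no common zero on $B$. So for small $\tau>0$, the Stein open sets $O_i=\{|s_i|^2>\tau\}$ satisfy
\[
B\subset O:=O_1\cup\dots\cup O_{p-1}.
\]
Being a union of $p-1$ Stein open sets, $O$ has $H^{p-1}(O,\cO)=0$.

Choose a smooth convex function $\chi$ which is constant near $-\infty$ and satisfies $\chi(t)=t$ for $t\ge\log\tau$. The forms
\[
\kappa_i=\kappa+dd^c\chi(\log|s_i|^2)
\]
are smooth and semipositive. They vanish on $O_i$ and equal $\kappa$ near $w_0$. Hence $\beta=\kappa_1\wedge\dots\wedge\kappa_p$ vanishes on $O$, and $T(\beta)>0$.

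Suppose that the claim fails. Since $\beta-\kappa^p$ is $\db$-exact, we have $\iota\beta=\db\eta$ for some $(0,p-1)$-form $\eta$ on $X$. On $O$ the form $\eta$ is $\db$-closed, hence $\db$-exact. After subtracting a $\db$-exact form, we may assume that $\eta$ vanishes near $B$.

Choose a smooth $(p,0)$-form $\mu$ on $X\setminus B$ with $\mu(\pi^r)=1$ on $W\setminus B$. On each leaf in $W\setminus B$, the form $\mu$ restricts to a holomorphic volume form. So on that leaf
\[
\beta=\mu\wedge\iota\beta=\mu\wedge\db\eta=d(\mu\wedge\eta).
\]
Therefore $T(\beta)=T(d(\mu\wedge\eta))=0$. This contradiction proves the claim.

\medskip
By Hodge theory, the class is represented by $\bar\alpha$ for a holomorphic $p$-form $\alpha\neq0$. Stokes' theorem and a pointwise computation give
\[
0\ne\int_X\alpha\wedge\bar\alpha\wedge\kappa^{n-p}
=\int_X\alpha\wedge\iota\kappa^p\wedge\kappa^{n-p}
=c\int_X\alpha(\pi^r)\,\kappa^n
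\]
for a universal constant $c$. The holomorphic function $\alpha(\pi^r)$ is constant, and we have shown that it is not zero. It remains to rescale $\alpha$.
\end{proof}

\subsection{Currents in the closure of a log canonical leaf}\label{sub:lccurrent}

\begin{prop}\label{prop:current}
Let $P$ be the closure of a log canonical leaf of dimension $>2k$. Let $W\subset P$ be a Poisson subvariety of least dimension with $W\not\subset B$. Then $W\setminus B$ carries an invariant current.
\end{prop}
\begin{proof}
By Lemma \ref{lem:min}, $W^\circ=W\setminus B$ is smooth, and $\pi$ has constant rank $2r$ on it. Write $F_w$ for the tangent space of the leaf at $w$.

Take $e\colon M\to P$ as in \S\ref{sub:nlc}. By Proposition \ref{prop:codim}, $\omega$ is a global section of $\Omega^2_M(\log E)$. Up to a sign convention, the lifted Hamiltonian fields satisfy
\begin{equation}\label{eq:ham}
\iota_{\xi_f}\omega=e^*df .
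\end{equation}

\medskip\noindent
{\bf Step 1:} \emph{Residue forms on a stratum.} A \emph{stratum} is either $M$ or a component of an intersection of some of the $E_i$. Choose a stratum $\Gamma$ of least dimension with $e(\Gamma)\subset W$ and $e(\Gamma)\not\subset B$. It exists by (R2). By (R3) its image is Poisson, so $e(\Gamma)=W$.

Let $E_1,\dots,E_c$ be the components of $E$ that contain $\Gamma$, with local equations $y_i$. Let $E'$ be the divisor cut on $\Gamma$ by the other components. By minimality of $\Gamma$, the open set $\Gamma^\circ=\Gamma\setminus e^{-1}(B)$ does not meet $E'$. The map $e\colon\Gamma^\circ\to W^\circ$ is proper.

There is an exact sequence
\[
0\to\cO_\Gamma^{\,c}\to T_M(-\log E)|_\Gamma\to T_\Gamma(-\log E')\to0,
\]
in which $u\in\CC^c$ gives the global section $\rho_u=\sum u_iy_i\partial_{y_i}$. The functions $\omega(\rho_u,\rho_{u'})$ are holomorphic on the compact manifold $\Gamma$, hence constant. Let $U\subset\CC^c$ be the kernel of this skew form. For $u\in U$,
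\[
\theta_u:=\iota_{\rho_u}\omega\ \in H^0\big(\Gamma,\Omega^1_\Gamma(\log E')\big).
\]
Let $a\colon\Gamma\setminus E'\to\mathcal A$ be the quasi-Albanese map \cite{Ii}. Here $\mathcal A$ is a semi-abelian variety, and $\theta_u=a^*\vartheta_u$ for an invariant form $\vartheta_u$ on $\mathcal A$. In particular $\theta_u$ is closed.

For $\gamma\in\Gamma^\circ$, put $K_\gamma=\bigcap_{u\in U}\ker\theta_u(\gamma)\subset T_\gamma\Gamma$.

\medskip\noindent
{\bf Step 2:} \emph{For general $\gamma\in\Gamma^\circ$ and $w=e(\gamma)$, we have $de(K_\gamma)=F_w$.}

By \eqref{eq:ham}, $\theta_u(\xi_f)=-(e^*df)(\rho_u)=0$ on $\Gamma$. So the lifted Hamiltonian fields lie in $K_\gamma$, and $de(K_\gamma)\supset F_w$.

For the other inclusion, consider $\varphi=(e,a)\colon\Gamma^\circ\to W^\circ\times\mathcal A$, and let $Y$ be its image. By generic smoothness, we may assume that the fibre $\Gamma_w$ of $e|_\Gamma$ is smooth, that $Y$ is smooth at $\varphi(\gamma)$, and that $\varphi$ is a submersion onto $Y$ at every point of the fibre of $\varphi$ through $\gamma$.

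Let $f$ be a local regular function with $\xi_f(w)=0$. The lift of $\xi_f$ is tangent to the projective manifold $\Gamma_w$. It is also tangent to $E$, so it acts on the line bundle of any divisor supported on $E$. By (R1), it therefore acts on an ample line bundle on $\Gamma_w$.

Hence its flow on $\Gamma_w$ is Zariski dense in a connected commutative linear algebraic group. The closure of the orbit of $\gamma$ under this group is complete and unirational, so $a$ is constant on it. By Borel's theorem it contains a fixed point $\gamma'$. Thus $\varphi(\gamma')=\varphi(\gamma)$, and $\xi_f(\gamma')=0$ in $T_{\gamma'}\Gamma$.

As a logarithmic vector, $\xi_f(\gamma')$ is then equal to $\rho_u$ for some $u\in\CC^c$. By \eqref{eq:ham} we get $\iota_{\rho_u}\omega=e^*df$ at $\gamma'$. The right-hand side kills every $\rho_{u'}$, so $u\in U$.

It follows that the covector $(df_w,-\vartheta_u)$ annihilates
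\[
d\varphi(T_{\gamma'}\Gamma)=T_{\varphi(\gamma)}Y=d\varphi(T_\gamma\Gamma).
\]
So $e^*df=\theta_u$ at $\gamma$ as well, and $df_w$ vanishes on $de(K_\gamma)$. The covectors $df_w$ obtained in this way fill $\ker\pi^\sharp_w$, which is the annihilator of $F_w$. Hence $de(K_\gamma)\subset F_w$.

\medskip\noindent
{\bf Step 3:} \emph{The current.} Let $\Theta=\theta_{u_1}\wedge\dots\wedge\theta_{u_j}$ be a non-zero product of maximal length, with $\Theta=1$ if $j=0$. At a general point its kernel is $K_\gamma$. By Step 2, the number $l=\dim\Gamma-j-2r$ is non-negative. Choose a K\"ahler form $\kappa_\Gamma$ on $\Gamma$. For a test form $\beta$ on $X\setminus B$, set
\[
T(\beta)=\int_{\Gamma^\circ}i^{j^2}\,\Theta\wedge\bar\Theta\wedge\kappa_\Gamma^l\wedge e^*\beta .
\]
This is the proper direct image of a closed positive form, so it is a closed positive current.

At a general point $\gamma$, the integrand depends on $\beta$ only through $e^*\beta|_{K_\gamma}$. By Step 2 it therefore depends only on $\beta|_{F_w}$, and it is positive when $\beta|_{F_w}$ is. So $T$ is non-zero and invariant.
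\end{proof}

\section{The dimension of the degeneracy loci}

We now combine the previous sections, give some examples, and describe what is left open.

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Put $B=D_{2k}$ and assume $\dim B\le2k$. By Proposition \ref{prop:forms}, it suffices to find an invariant current on some $W\setminus B$. In case ii) it is given by Proposition \ref{prop:current}.

In case i), choose a faithful subvariety $V\not\subset B$ of least dimension. There is one, since $X$ is faithful. Let $2m>2k$ be the maximal dimension of the leaves in $V$. The leaves of this dimension are characteristic by Lemma \ref{lem:char}, so they are algebraic. By Lemma \ref{lem:leaf} and minimality, $V$ is the closure of a single leaf.

If this leaf is log canonical, we apply Proposition \ref{prop:current}. Otherwise let $\Sigma$ be a component of $\Nlc(V)$. It is faithful by Proposition \ref{prop:descent}, so $\Sigma\subset B$ by minimality. By Proposition \ref{prop:codim},
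\[
2m-3\le\dim\Sigma\le 2k .
\]
Hence $m=k+1$. But then $V\setminus B$ is the leaf itself, and integration over it is an invariant current.

Finally, if $\alpha(\pi^r)=1$ then $\pi^r$ has no zeros, so $D_{2k}\subset D_{2r-2}=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
If $2k\ge\rk\,\pi$, then $D_{2k}=X$ and there is nothing to prove. So let $2k<\rk\,\pi$. A Fano manifold has no holomorphic forms of positive degree, so the second alternative in Theorem \ref{thm:B} cannot occur.

i) Suppose that $\dim B\le2k$, and choose $V$ and $m$ as in the previous proof. If $m\ge k+2$, that proof applies unchanged and gives a contradiction.

If $m=k+1$, we use Bott's vanishing theorem, as in \cite{Po}. All leaves in $V\setminus B$ have dimension $2m$ and are characteristic. Choose $W\subset V$ as in Lemma \ref{lem:min}, and put $q=\dim W-2m$. On $W\setminus B$ the modular vector field is tangent to the leaves. So $\nabla_{\xi_f}\nu=\mathcal L_{\xi_f}\nu$ is a well-defined holomorphic connection on $K_X|_{W\setminus B}$ along the leaves.

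By Bott's argument, $c_1(K_X)^{q+1}=0$ in $H^{q+1}(W\setminus B,\Omega^{q+1})$. Now cut $W$ by $2k+1$ general very ample divisors. The result misses $B$, so it is a projective submanifold of $W\setminus B$ of dimension $q+1$. As $-K_X$ is ample on it, we have a contradiction.

ii) Being log canonical is a Zariski open condition on the divisor of $\pi^{n/2}$ \cite{DK}. So the general member of the component is log canonical, and it satisfies the bound by Theorem \ref{thm:B}. The condition $\dim D_{2k}\ge2k+1$ is closed, by semicontinuity of fibre dimension.

iii) We verify the hypothesis of i), which here concerns leaves of dimension $n$ and $n-2$. The open leaf is algebraic. At a smooth point of the reduced divisor $\Delta$, the isotropy is the non-abelian two-dimensional Lie algebra, which is not unimodular. So a characteristic leaf of dimension $n-2$ lies in the singular locus of $\Delta$. That locus has dimension at most $n-2$, so the leaf is algebraic.
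\end{proof}

\subsection{Examples}

\begin{ex}
Let $\pi$ be generically symplectic, and suppose that its degeneracy divisor is reduced with normal crossings. Then $\pi$ is log canonical. On a Fano manifold, Theorem \ref{thm:C} ii) gives Bondal's conjecture on every component of the space of Poisson structures that passes through $\pi$. For instance, this applies to all components through a generically symplectic toric structure on $\mathbb P^{2m}$.
\end{ex}

\begin{ex}[Almost regular structures]
Let $X$ be Fano. Let $\pi$ be a generically non-degenerate section of $\wedge^2D$, where $D$ is a regular foliation of dimension $2m$. This is the holomorphic form of the description of almost regular structures in \cite{AZ}. By a theorem of Druel \cite{Dr}, $D$ is given by the fibres of a smooth morphism.

Let $\Delta$ be the divisor of $\pi^m\in H^0(X,\det D)$, and suppose that $(X,\Delta)$ is log canonical. Then the open leaf of a general fibre is log canonical. By Theorem \ref{thm:B} ii), Bondal's conjecture holds for $\pi$.
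\end{ex}

\begin{ex}\label{ex:trans}
The hypothesis of Theorem \ref{thm:B} i) is a real restriction. Let $\zeta_1,\zeta_2,\zeta_3$ be a general basis of the Lie algebra of the torus of $(\mathbb P^1)^3$. On $\mathbb P^1\times(\mathbb P^1)^3$ consider
\[
\pi=y^2\partial_y\wedge\zeta_1+\zeta_2\wedge\zeta_3 .
\]
The general leaves in the divisor $y=0$ are characteristic and transcendental. This structure is nevertheless covered by Theorem \ref{thm:C} ii), as one sees by replacing $y^2$ with $y(y-t)$.
\end{ex}

\subsection{Conclusions}\label{sub:concl}

The proofs above show what a counterexample to either conjecture would have to contain. If Beauville's bound fails for $D_{2k}$, then no leaf of dimension $>2k$ is log canonical, and some faithful subvariety has transcendental leaves of dimension $>2k$. If Bondal's bound fails, these leaves have dimension at least $2k+4$.

Algebraicity is used in Lemma \ref{lem:leaf}, and in the extension and vanishing theorems behind Propositions \ref{prop:codim} and \ref{prop:current}. We do not know substitutes for these along transcendental leaves, and that case of the conjectures is not settled here.

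\end{document}
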